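# Poisson–Dirichlet cycles in the interacting Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Bose gas in $\mathbb R^d$, $d\ge3$, with $\theta$ spin states and a bounded repulsive pair potential of finite range. The temperature and the chemical potential are arbitrary positive numbers, and the coupling is small but independent of the volume. We prove that a positive fraction of the particles lie in macroscopic Feynman cycles, and that the relative lengths of these cycles converge to the Poisson–Dirichlet distribution PD($\theta$). For $\theta\ge2$ it follows that the gas is ferromagnetic. The proof finds an exact random wire model inside the gas and studies it by counting Eulerian circuits.

## 1. Introduction

Feynman [Fey] proposed to read the transition of a Bose gas in the geometry of its path integral. Particles are Brownian paths that join up into cycles, and at low temperature some cycles should have lengths proportional to the volume. The Poisson–Dirichlet conjecture [GUW, Uel2] adds that the joint law of these lengths is universal when $d\ge3$.

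This picture has been established for the ideal gas, and for models whose interaction does not depend on the positions of the paths [Süt1, BU, EP]. For spatial interactions, Benassi and Ueltschi [BeU] introduced the random wire model, a lattice loop soup made of links and pairings. They showed that its even loop correlations are of Poisson–Dirichlet type when it represents the XY model. Quitmann and Taggi [QT] obtained macroscopic loops in a class of lattice loop soups, including a variant of the Bose gas where each Brownian path is replaced by one lattice step; see [KTW] for recent results on lattice permutations. The proofs in [BeU, QT] rest on reflection positivity, which is not known for the Bose gas itself, and [QT] lists the continuum problem as open. (Sütő [Süt2] has announced a proof of condensation through long cycles for potentials of positive type. We do not use it.)

This article treats the continuum gas with a true pair interaction, in the thermodynamic limit at fixed weak coupling. We prove both that macroscopic cycles exist and that their relative lengths have the Poisson–Dirichlet law. For bosons with spin we deduce long-range order of the spins at positive temperature. Polarisation of the ground state is due to Eisenberg and Lieb [EL], and a comparable magnetisation law for the lattice Heisenberg ferromagnet appears in [OAI].

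The proof has three parts.

1. We condition on most of the paths in such a way that the remaining ones are paired exactly as in a random wire model.
2. The BEST theorem expresses connection probabilities of wires by the Green function of a random walk. Combined with a multiscale argument, this shows that the loops through a single vertex of high degree spread over the whole box.
3. All excursions from that vertex are short. They are joined by an Ewens permutation, which gives the Poisson–Dirichlet law.

Several ingredients are borrowed. The conditioning combines Doeblin's splitting with Edwards–Sokal bonds [ES]. The BEST theorem was applied to Markov paths and loops in [Din, LJ]. Lemma 7.2 is inspired by the protected Ward identities of [DSZ], and the binary trees of bad sites are as in [Rát].

Section 2 lists the notation. The model is defined in Section 3, the conjecture is recalled in Section 4, and the results are stated in Section 5. Section 6 constructs the wire representation, Section 7 studies its loops, and Section 8 completes the proofs.

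## 2. Notation

- $\Lambda=(-L,L)^d$, and $B(x,R)$ is the cube of centre $x$ and radius $R$ for the sup norm $|\cdot|$.
- $N$ is the number of particles, and $\ell_1\ge\ell_2\ge\dots$ are the cycle lengths, padded with zeros.
- $X(x,R)=\sum_i\int_0^\beta 1\{\omega_i(s)\in B(x,R)\}\,ds$ is the total time that the paths spend in $B(x,R)$.
- $m_e$ is the number of links on the edge $e$. Two thresholds for it are denoted $K<K'$.
- $o$ is the root of a network, and $S$ is the set of links on loops through $o$.
- $\mathcal E_A(f)=\sum_{(x\to y)\in A}(f(x)-f(y))^2$ for a set of arcs $A$.
- $c,C$ are positive constants that do not depend on $L$. Before Section 8 they do not depend on the coupling $\varepsilon$ either. "With high probability" and $o(1)$ refer to $L\to\infty$.

## 3. Setting

### 3.1. Paths and cycles

Fix $d\ge3$, $\theta\in\mathbb N$, $\beta>0$ and $\mu>0$. The potential $v:\mathbb R^d\to[0,\infty)$ is measurable, even and bounded. It vanishes for $|z|>r_0$, and it is bounded below by a positive constant near the origin. We put $r=r_0+8$ and $\|v\|=\sup v$. For $0<\varepsilon\le1$, the Hamiltonian

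$$-\sum_{i=1}^N\Delta_i+\varepsilon\sum_{i<j}v(x_i-x_j)$$

acts on the symmetric subspace of $L^2(\Lambda;\mathbb C^\theta)^{\otimes N}$, with Dirichlet boundary conditions. We write $\langle\cdot\rangle$ for the grand-canonical Gibbs state.

Let $W^t_{a,b}$ be the Brownian bridge measure of total mass $p_t(a,b)=(4\pi t)^{-d/2}e^{-\|a-b\|_2^2/4t}$, restricted to paths in $\Lambda$. By the Feynman–Kac formula [Gin], the partition function is

$$Z=\sum_{N\ge0}\frac{e^{\beta\mu N}}{N!}\sum_{\pi\in\mathcal S_N}\theta^{\#\text{cycles}(\pi)}\int_{\Lambda^N}dx\int\prod_{i=1}^NW^\beta_{x_i,x_{\pi(i)}}(d\omega_i)\,e^{-H},\tag{3.1}$$

where

$$H=\sum_{i<j}U(\omega_i,\omega_j),\qquad U(\omega,\omega')=\varepsilon\int_0^\beta v(\omega(s)-\omega'(s))\,ds.$$

Let $\mathbb P$ be the corresponding probability measure. A **path** always has duration $\beta$, and the **length** of a cycle is its number of paths. Let $N_a$ be the number of particles in spin state $a$. The law of $(N_1,\dots,N_\theta)$ in the Gibbs state is obtained by giving each cycle an independent uniform spin state.

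Grouping the paths into cycles turns (3.1) into $\sum_j\frac1{j!}\int e^{-H}d\lambda^{\otimes j}$, with $\lambda=\theta\sum_k\frac1ke^{k\beta\mu}\int dx\,W_{x,x}^{k\beta}$. We use two standard consequences.

*Insertion.* For $F\ge0$ and with $\boldsymbol\omega$ denoting the configuration,

$$\mathbb E\sum_{\text{cycles }\gamma}F(\gamma,\boldsymbol\omega\setminus\gamma)=\mathbb E\int\lambda(d\gamma)\,e^{H(\boldsymbol\omega)-H(\boldsymbol\omega\cup\gamma)}F(\gamma,\boldsymbol\omega).\tag{3.2}$$

*Replacement.* Mark a portion of a cycle that runs from $a$ to $b$ in time $t$. By the Markov property, the weight factorises into the weight of the rest and

$$e^{\mu t}\,W^t_{a,b}(d\omega)\,e^{-(\text{interaction of }\omega\text{ with itself and with the rest})}.\tag{3.3}$$

The weight of the rest does not change if $t$ is increased by a multiple of $\beta$.

### 3.2. Basic properties

**Proposition 3.1.**

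(a) *The event $\mathcal B=\{N+H+\sum_i\operatorname{diam}\omega_i\le C|\Lambda|/\varepsilon\}$ has high probability.*

(b) *For every $R$ there is $C_R$ such that, for disjoint cubes $B(x_1,R),\dots,B(x_k,R)$,*

$$\mathbb P\big(X(x_i,R)>C_R/\varepsilon\text{ for all }i\big)\le e^{-k/\varepsilon}.$$

*Proof.* Tile space with equal cubes $\square$, small enough that $v\ge c$ on $\square-\square$. If $N_\square(s)$ is the number of paths in $\square$ at time $s$, then

$$H\ge c\varepsilon\int_0^\beta\sum_\square N_\square(s)\big(N_\square(s)-1\big)\,ds.\tag{3.4}$$

(a) By (3.4) and Cauchy–Schwarz, $H/2\ge AN-C_A|\Lambda|/\varepsilon$ for every $A$. Since $Z\ge1$, the expectation of $\exp(N+H/2+\sum\operatorname{diam}\omega_i)$ is at most $e^{C_A|\Lambda|/\varepsilon}$ times the partition function of an ideal gas whose paths have weight $e^{\beta\mu+1-A+\operatorname{diam}\omega}$. The kernel $\int e^{\operatorname{diam}\omega}W^\beta_{a,b}(d\omega)$ is dominated by a bounded integrable function of $a-b$. The logarithm of that partition function is therefore at most $|\Lambda|\sum_k(Ce^{-A})^k$. Take $A$ large and apply Markov's inequality.

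(b) Let $\Gamma$ be the Gibbs state with chemical potential $\mu+f(x)$, where $0\le f\le1$. We claim that $\bar n=\max_\square\operatorname{Tr}\Gamma N_\square$, which is finite by (3.4), is at most $C/\varepsilon$.

Take a maximising cube $\square$ and smooth functions $\chi,\eta$ with $\chi^2+\eta^2=1$. We require that $\eta=1$ on $\square$ and that $\eta$ is supported inside a cube $B$ of fixed size. The isometry $u\mapsto\chi u\oplus\eta u$ maps $\Gamma$ to a state on the tensor product of two Fock spaces. Its marginals $\Gamma_\chi,\Gamma_\eta$ have reduced density matrices $\chi^{\otimes k}\Gamma^{(k)}\chi^{\otimes k}$ and $\eta^{\otimes k}\Gamma^{(k)}\eta^{\otimes k}$; see [Lew].

Let $\Omega$ be the grand-canonical free energy functional. Subadditivity of entropy, the IMS formula and $v\ge0$ give

$$\Omega(\Gamma)\ge\Omega(\Gamma_\chi)+\Omega(\Gamma_\eta)-C\bar n.$$

As $\Gamma$ minimises $\Omega$, we get $\Omega(\Gamma_\eta)\le C\bar n$. The kinetic and entropy terms of $\Omega(\Gamma_\eta)$ are together at least the free energy of the ideal Dirichlet gas in $B$ at zero chemical potential, which is finite. Hence $c\varepsilon(\bar n^2-\bar n)\le C(1+\bar n)$, and the claim follows.

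Now let $f$ be the indicator of the union of the $k$ cubes. Then $\mathbb E\exp\sum_iX(x_i,R)=Z(\mu+f)/Z(\mu)$. By the claim, the derivative of $\log Z(\mu+tf)$ is at most $(C_R-1)k/\varepsilon$ for $t\in[0,1]$ and a suitable $C_R$. Markov's inequality gives (b). ∎

## 4. Cycle lengths and the Poisson–Dirichlet distribution

Let $Y_1,Y_2,\dots$ be independent Beta$(1,\theta)$ variables. PD($\theta$) is the law of the decreasing rearrangement of $Y_1,(1-Y_1)Y_2,(1-Y_1)(1-Y_2)Y_3,\dots$. The conjecture for the Bose gas is that $(\ell_j/|\Lambda|)_{j\ge1}$ converges to a positive multiple of a PD($\theta$) sequence. Throughout, convergence of sequences refers to finite-dimensional distributions.

The usual heuristic relies on an effective split–merge process [BeU, Section 4.2]. We use the following fact instead.

**Lemma 4.1.** *Let $w_1,\dots,w_s$ be positive numbers with sum $1$. Choose a permutation of $\{1,\dots,s\}$ with probability proportional to $\theta^{\#\mathrm{cycles}}$. As $\max_iw_i\to0$, the ranked total weights of its cycles converge in law to* PD($\theta$).

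*Proof.* Sample $k$ independent indices with law $(w_i)$. They are distinct with probability tending to $1$. When they are, the cycles induce on them the Ewens partition with parameter $\theta$, which is the sampling partition of PD($\theta$). By Kingman's continuity theorem, convergence of all sampling partitions implies convergence of the ranked weights [Pit, Chapters 2 and 3]. ∎

## 5. Main results — Macroscopic cycles and magnetisation

**Theorem 5.1.** *Let $d,\theta,\beta,\mu,v$ be as in Section 3.1. There are $\varepsilon_0,c,C>0$ such that the following holds for every fixed $\varepsilon\in(0,\varepsilon_0)$. Every sequence $L\to\infty$ has a subsequence along which*

$$\frac1{|\Lambda|}(\ell_1,\ell_2,\dots)\ \Longrightarrow\ \rho\cdot(Z_1,Z_2,\dots).$$

*Here $(Z_j)$ has law* PD($\theta$)*, the random variable $\rho$ is independent of $(Z_j)$, and $c/\varepsilon\le\rho\le C/\varepsilon$ almost surely.*

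By Proposition 3.1(a), macroscopic cycles thus contain a fraction of the particles that is bounded below uniformly in $\varepsilon$. Relative lengths converge without passing to a subsequence. For instance, $(\ell_j/\ell_1)_j\Rightarrow(Z_j/Z_1)_j$.

**Theorem 5.2.** *Assume in addition that $\theta\ge2$. Along the same subsequence,*

$$\Big(\frac{N_a-N/\theta}{|\Lambda|}\Big)_{a=1}^\theta\ \Longrightarrow\ \rho\cdot\Big(|u_a|^2-\frac1\theta\Big)_{a=1}^\theta,$$

*where $u$ is uniform on the unit sphere of $\mathbb C^\theta$ and independent of $\rho$. In particular, the spins have long-range order:*

$$\liminf_{L\to\infty}|\Lambda|^{-2}\big\langle(N_1-N_2)^2\big\rangle>0.$$

The potential need not be of positive type. We do not show that $\rho$ is deterministic, since we do not exclude coexistence of several phases with macroscopic cycles. Hard cores are not covered. We also do not address off-diagonal long-range order, which is a separate question [Uel1].

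## 6. Random wire representation of the Bose gas

### 6.1. Boxes

Let $M=M(d)$ be a large integer, fixed in Lemma 7.3. Let $n$ be maximal with $M^nn!\le2L-4\sqrt L$. Put

$$M_k=Mk\quad(k<n),\qquad s_k=M_1\cdots M_k,\qquad M_n=\lfloor(2L-4\sqrt L)/s_{n-1}\rfloor.$$

Then $Mk\le M_k\le M^2(k+1)^2$, $n\le\log L$ for large $L$, and $s_n/2L\to1$.

Let $Q_n\subset\mathbb Z^d$ be a cube of side $s_n$, centred at the origin up to rounding. It is the only **$n$-box**. Each $k$-box is divided into $M_k^d$ equal $(k-1)$-boxes, its *children*. The $0$-boxes are the sites. Two boxes of the same level are *adjacent* if they share a face.

Let $E$ be the set of nearest-neighbour edges that touch $Q_n$. We also set

$$k_0=\lceil\log_2\log\log L\rceil,\qquad V_0=s_{k_0}^d,\qquad K'=V_0^4.$$

Both $V_0$ and $K'$ tend to infinity, and both are $(\log L)^{o(1)}$.

### 6.2. Links, chains, and pairings

Let $e=\{x,y\}\in E$, with $x$ even and $y$ odd. A path is a **candidate** for $e$ if it starts in $B(x,\frac14)$, ends in $B(y,\frac14)$, and stays in $B(x,2)$. Let $w(a,b)$ be the $W^\beta_{a,b}$-mass of the candidates with endpoints $a,b$. Put $\kappa=\frac12\min w>0$, the minimum being over $a\in B(x,\frac14)$ and $b\in B(y,\frac14)$.

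We define a symmetric function $\bar U\ge U$. If neither path is a candidate, $\bar U=U$. If $\omega$ is a candidate for an edge with even endpoint $x$, then

$$\bar U(\omega,\omega')=\varepsilon\|v\|\cdot\begin{cases}\int_0^\beta1\{\omega'(s)\in B(x,r_0+2)\}\,ds&\text{if $\omega'$ is not a candidate,}\\ \beta\,1\{|x-x'|\le r_0+4\}&\text{if $\omega'$ is a candidate with even endpoint $x'$.}\end{cases}$$

Thus $\bar U$ depends on a candidate only through its edge. Moreover,

$$\sum_{\omega'\ne\omega}\bar U(\omega,\omega')\le\varepsilon\|v\|\,X(z,R+r)\qquad\text{whenever }\omega\subset B(z,R).\tag{6.1}$$

Given the paths, we add independent marks, and we keep the notation $\mathbb P$.

- Each candidate with endpoints $a,b$ tosses a coin, with probability of heads $\kappa/w(a,b)\le\frac12$.
- Each pair of paths is joined by a **bond** with probability $1-e^{U-\bar U}$.

A **link** is a candidate with heads and without bonds. A path is **plain** if it is not a link and has no bonds. Let $m_e$ be the number of links on $e$; we label them in uniformly random order.

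Two links are never consecutive in a cycle. After deleting the links, there remain complete cycles and open **chains**. Each chain runs from the vicinity of an odd site to that of an even site. Let $D$ be the directed multigraph on the endpoints of $E$ whose arcs are the links and the chains. In-degrees and out-degrees agree. The configuration defines a **routing** of $D$, that is, a bijection from incoming to outgoing arcs at each vertex. A routing decomposes $D$ into loops.

Let $\mathcal F$ be generated by the numbers $m_e$ and by the paths that are not links, with their marks.

**Proposition 6.1.** *Given $\mathcal F$, the routing has the law $\mathbb P_D$ with weights $\theta^{\#\mathrm{loops}}$.*

*Proof.* In the weight of a marked configuration, a pair without a bond contributes $e^{-\bar U}$. So all pair factors that involve a link are determined by $\mathcal F$. A routing prescribes the endpoints $a,b$ of each link. Integrating over the path of that link then gives $w(a,b)\cdot\kappa/w(a,b)=\kappa$. The only factor that still depends on the routing is $\theta^{\#\text{loops}}$. ∎

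This is the law of the pairings in the random wire model of [BeU] with loop parameter $\alpha=2\theta$, given the links and an orientation of the loops.

### 6.3. Most edges carry many links

**Proposition 6.2.** *For every $p\in(0,1)$ there are $c_0,\varepsilon_0>0$ with the following property. Let $\varepsilon<\varepsilon_0$, $K=\lfloor c_0/\varepsilon\rfloor$ and $T=\{e\in E:m_e\notin[K,K')\}$. Then, for large $L$,*

$$\mathbb P(F\subset T)\le p^{|F|}\qquad\text{for all }F\subset E.$$

*Proof.* Choose $R_1>r$ such that the lowest Dirichlet eigenvalue of $-\Delta$ in $B(0,R_1-r)$ is at most $\mu/2$. Put $R_2=R_1+r+2$. Choose $\delta>0$ with $\|v\|\delta(1+2\beta)\le\beta\mu/4$, and let $\gamma>0$ be small. Let $n_e$ be the number of candidates for $e$, and $x$ the even endpoint of $e$.

We have $\beta m_e\le X(x,R_2)$ and $K'\to\infty$. So for large $L$, each $e\in T$ satisfies one of the following:

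1. $X(x,R_2)>C_{R_2}/\varepsilon$;
2. $X(x,R_1)\le\delta/\varepsilon$;
3. neither 1 nor 2 holds, and $n_e<\gamma/\varepsilon$;
4. 1 does not hold, $n_e\ge\gamma/\varepsilon$, and $m_e<K$.

Fix $q>0$, and consider $j$ edges whose cubes $B(x,R_2)$ are disjoint. We show that they all fall in a given case with probability at most $q^j$, once $\gamma,c_0,\varepsilon$ are small. Case 1 is Proposition 3.1(b). In cases 2 and 3 we treat one edge at a time. Let $\mathcal A$ be the event for this edge and $\mathcal A'$ the event for the other edges. Modifications inside $B(x,R_2)$ do not affect $\mathcal A'$.

*Case 2.* Let $k=\lceil\delta/\varepsilon\rceil\le2\delta/\varepsilon$. The cycles of length $k$ inside $B(x,R_1-r)$ have $\lambda$-mass at least $e^{k\beta\mu/2}/k$. On $\mathcal A$, inserting one of them increases $H$ by at most

$$\varepsilon\|v\|(k\delta/\varepsilon+\beta k^2)\le k\beta\mu/4.$$

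The new configuration contains at most $1+1/\beta$ such cycles. Hence (3.2) gives $\mathbb P(\mathcal A\cap\mathcal A')\le Cke^{-k\beta\mu/4}\,\mathbb P(\mathcal A')$.

*Case 3.* Define

$$\Phi=\sum_i\iint_{0<s<t<\beta}\frac{1\{\omega_i[s,t]\subset B(x,R_1+1)\}}{p_{t-s}(\omega_i(s),\omega_i(t))}\,ds\,dt.$$

Every path that visits $B(x,R_1)$ contributes at least $c$ to $\Phi$. This is clear if it stays in $B(x,R_1+1)$. Otherwise there is a time interval $I$ during which it stays in that cube and has diameter at least $1$. We then use $1/p_t(a,b)\ge c|a-b|^{d+6}t^{-3}$ and the Garsia–Rodemich–Rumsey inequality [GRR], valid for continuous $\omega$:

$$(\operatorname{diam}\omega(I))^{d+6}\le C|I|\iint_{I\times I}\frac{|\omega(s)-\omega(t)|^{d+6}}{|s-t|^3}\,ds\,dt.$$

At least $X(x,R_1)/\beta$ paths visit $B(x,R_1)$. Thus $\Phi\ge c/\varepsilon$ on $\mathcal A$.

In $\mathbb E[\Phi\,1_{\mathcal A\cap\mathcal A'}]$, integrate out the portion $\omega_i[s,t]$ using (3.3). The heat kernels cancel, so the result is at most $e^{\beta\mu}$ times the weight of the rest.

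Now fill the gap with a trajectory on $[s,t+4\beta]$ that stays in $B(x,R_1+2)$ and is a candidate for $e$ during $[2\beta,3\beta]$. Its first and last legs have durations between $\beta$ and $2\beta$. Its interaction is at most $\varepsilon\|v\|(5C_{R_2}/\varepsilon+25\beta)\le C$. These fillings therefore have total weight at least $c$.

The new configuration has at most $\gamma/\varepsilon+5$ candidates for $e$. The rest is recovered from it by choosing one candidate and the times $s,t$. It follows that

$$\frac c\varepsilon\,\mathbb P(\mathcal A\cap\mathcal A')\le C\Big(\frac\gamma\varepsilon+5\Big)\mathbb P(\mathcal A').$$

This gives the factor $q$ when $\gamma$ and $\varepsilon$ are small.

*Case 4.* Condition on the paths. By (6.1), each candidate for $e$ is a link with probability at least some $c'>0$. Two such events share only one bond variable, so their covariance is at most $\varepsilon\beta\|v\|$. With $c_0=c'\gamma/2$, Chebyshev's inequality bounds the probability of $m_e<K$ by $C\varepsilon/\gamma$. These events are conditionally independent for our $j$ edges.

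Finally, any $F$ contains $j\ge c|F|$ edges with disjoint cubes. If $F\subset T$, at least a quarter of them fall in the same case. So $\mathbb P(F\subset T)\le(8q^{1/4})^j\le p^{|F|}$ for $q$ small. ∎

## 7. Loops of random wire networks

### 7.1. Connection probabilities and the Green function

A **network** is a finite directed multigraph $D$ with equal in- and out-degrees and with a root $o$. Isolated vertices are ignored. The bijections at the vertices other than $o$ divide the arcs into **excursions** from $o$ to $o$, and **closed loops**, which avoid $o$.

Summing over the bijection at $o$ always gives the factor $\theta(\theta+1)\cdots(\theta+\deg o-1)$, where $\deg$ is the out-degree. Under $\mathbb P_D$, the other bijections therefore have weights $\theta^{\#\text{closed loops}}$. Given them, the excursions are joined by a permutation with weights $\theta^{\#\text{cycles}}$. In the rest of this section we disregard the bijection at $o$.

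Let $\tau(D)$ be the number of routings without closed loops, and let $\mathbb P^0_D$ be the uniform law on them. On functions with $f(o)=0$, define

$$\mathcal L f(x)=\sum_{\text{arcs }x\to y}(f(x)-f(y)),\qquad x\ne o.$$

The BEST theorem [AB], combined with the matrix-tree theorem, states that

$$\tau(D)=\det\mathcal L\;\prod_{x\ne o}(\deg x-1)!\,.\tag{7.1}$$

When $\tau(D)>0$ we put $G=\mathcal L^{-1}$, extended by zero to $o$ and to isolated vertices. To **cut** an arc $x\to y$ is to replace it by an *exit* $x\to o$ and an *entrance* $o\to y$. Cutting does not decrease $\mathcal E_D(f)$ when $f\ge0$ and $f(o)=0$.

**Lemma 7.1.** *Assume $\tau(D)>0$.*

(a) *$2\langle f,\mathcal Lf\rangle=\mathcal E_D(f)$, and $0\le G(x,y)\le\min\{G(x,x),G(y,y)\}$.*

(b) *Cutting $x\to y$ multiplies $\tau$ by $1+G(y,x)$.*

(c) *Under $\mathbb P^0_D$, the excursion that begins with a given arc $o\to y$ contains a given arc $x\to x'$, $x\neq o$, with probability $G(y,x)$.*

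*Proof.* (a) The identity follows from the equality of in- and out-degrees. The number $G(x,y)\deg y$ counts the expected visits to $y$ by the random walk from $x$, killed at $o$. So $0\le G(x,y)\le G(y,y)$. Reversing all arcs transposes $G$, which gives the other bound.

(b) Cutting adds $\delta_x\delta_y^{\mathsf T}$ to $\mathcal L$ and keeps the degrees away from $o$. Apply (7.1).

(c) We may assume $y\ne o$. If $x'=o$, glue the two arcs into one arc $x\to y$. By (7.1), this multiplies $\tau$ by $1-G(y,x)$. The routings that are lost are exactly those in the event.

If $x'\ne o$, first cut $x\to x'$. This does not change the number of routings in the event. It multiplies $\tau$ by $1+G(x',x)$, and by the Sherman–Morrison formula it divides $G(y,x)$ by the same factor. ∎

From now on, the vertices of $D$ are the endpoints of $E$. Each $e\in E$ carries $m_e$ labelled links, directed from even to odd, and the other arcs are arbitrary. The set of links that lie on excursions is denoted $S$. The next lemma says that links are unlikely to be missing from $S$ at places where $S$ conducts well.

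**Lemma 7.2.** *Let $A,B$ be sets of links. Let $x_a$ denote the tail of $a$ for all $a\in A$, or the head of $a$ for all $a\in A$. Let $Z$ be a set of endpoints of links of $B$, containing at least one endpoint of each. Consider the event that $A\cap S=\emptyset$, $B\subset S$, and that every $f$ with $f(o)=0$ satisfies*

$$f(z)^2\le\sigma\,\mathcal E_S(f)\ \ (z\in Z),\qquad\sum_{a\in A}f(x_a)^2\le\eta\Big(\mathcal E_S(f)+\sum_{z\in Z}f(z)^2\Big).\tag{7.2}$$

*Its $\mathbb P_D$-probability is at most $(1+2\sigma)^{|B|}(\theta\sqrt{8\eta})^{|A|}$.*

*Proof.* By reversing all arcs, we may assume that the $x_a$ are tails. Condition on the closed loops that contain no link of $A$, and assume that the event is still possible. Delete these loops and cut $A$; call the result $D_1$. The remaining routings are those of $D_1$ without closed loops. Their weights lie between $1$ and $\theta^{|A|}$, so the conditional law is at most $\theta^{|A|}\mathbb P^0_{D_1}$.

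Next cut the links of $B$ one by one, obtaining $D_2$. In any intermediate network, the function $f=G(\cdot,z)$ with $z\in Z$ has energy $2f(z)$. The first inequality in (7.2), for any routing in the event, then gives $G(z,z)\le2\sigma$. By Lemma 7.1,

$$\tau(D_2)\le(1+2\sigma)^{|B|}\tau(D_1).$$

It remains to bound the $\mathbb P^0_{D_2}$-probability of the event by $(8\eta)^{|A|/2}$. Call the entrances and exits that come from $A$ *marked*. On the event, each excursion with a marked entrance has a marked exit, and it uses no arc that comes from $S$.

We reveal these excursions one at a time and delete them. Given the past, the routing of the remaining network $D'$ has law $\mathbb P^0_{D'}$. Suppose that $j$ marked entrances and $j$ marked exits remain, and that the event is still possible. Then (7.2) implies

$$\sum_{a\in A}f(x_a)^2\le2\eta\,\mathcal E_{D'}(f)\qquad\text{for all }f\ge0\text{ with }f(o)=0.$$

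Let $h=\sum G(\cdot,x_a)$, where the sum is over the remaining marked exits and $G$ is computed in $D'$. Then

$$\tfrac12\mathcal E_{D'}(h)=\sum h(x_a)\le\sqrt{2\eta j\,\mathcal E_{D'}(h)},$$

so that $\mathcal E_{D'}(h)\le8\eta j$. Each marked entrance $o\to y$ contributes $h(y)^2$ to this energy. Hence one of them has $h(y)\le\sqrt{8\eta}$, and we reveal its excursion next. By Lemma 7.1(c), it has a marked exit with probability $h(y)$. There are $|A|$ such steps. ∎

### 7.2. Good boxes

An edge is **thin** if $m_e<K$. A site is **good** if none of its $2d$ edges is thin and each of them carries at least $K/2$ links of $S$. A box of positive level is good if at most one of its children is bad.

Let $Q$ be a good box. Its **holes** are the maximal bad boxes inside it, and the sites outside the holes form its **core**. Holes of level $j$ cover at most a fraction $M_{j+1}^{-d}$ of $Q$. In particular, the core contains at least half of $Q$ when $M$ is large. Goodness and cores make sense for any set of links $S$, and they increase with $S$.

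Define $\nu_xf=f(x)$ for sites, and let $\nu_Qf$ be the average of $\nu_qf$ over the good children $q$ of $Q$.

For a $j$-box $q$ and $j\le i<n$, let $\mathcal U_i(q)$ be the union of the $(i+1)$-box containing $q$ and the boxes adjacent to that box. We say that $q$ is **attached** to $Q$ if there is a sequence of good boxes, ending with $Q$, such that:

- the first box is a $j$-box equal or adjacent to $q$;
- each later box is adjacent to the previous one, or is its parent;
- for $i<n$, the $i$-boxes of the sequence lie in $\mathcal U_i(q)$.

Core sites and holes of $Q$ are attached to $Q$. A set of sites is **sparse** if it has at most $8^i$ points in each $i$-box, for all $i$.

**Lemma 7.3.** *For a suitable large $M=M(d)$, there are $C_1,C_2$ depending only on $d$ such that the following holds for every good box $Q$.*

(a) *Every bad $j$-box $q$ attached to $Q$ contains a sparse set of $2^j$ bad sites attached to $Q$. This set belongs to a list of at most $C_2^{2^j}$ sets that depends only on $q$.*

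(b) *If $A$ is a sparse set of sites attached to $Q$, then $\sum_{x\in A}(f(x)-\nu_Qf)^2\le C_1\mathcal E_S(f)/K$.*

(c) *If a $j$-box $q\subset Q$ and all its ancestors up to $Q$ are good, then $(\nu_qf-\nu_Qf)^2\le C_116^{-j}\mathcal E_S(f)/K$.*

*Proof.* Since $d\ge3$, a rectangular grid with sides at least $2$ stays connected after the removal of any two cells.

(a) Let $j\ge1$, and let $q'$ be the first box of the sequence that attaches $q$. Consider the grid of children of $q$ and $q'$. Take a connected component of good cells that meets $q'$. Its outer boundary consists of bad cells, at most one of which lies in $q'$.

If this boundary has at least three cells, two of them lie in $q$. If it has at most two, the component and its boundary fill the grid, so the boundary contains all bad children of $q$. In both cases, two bad children of $q$ are adjacent to the component. They are attached to $Q$: go through the component to a child of $q'$, then to $q'$, and follow the old sequence.

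Iterating yields $2^j$ sites, with at most $2^i$ in each $i$-box. The number of possibilities is at most $\prod_{i\le j}M_i^{2d\,2^{j-i}}\le C_2^{2^j}$.

(b, c) Write $\mathcal E^W$ for the part of $\mathcal E_S(f)$ due to links inside $W$. We claim that adjacent good $i$-boxes satisfy

$$(\nu_qf-\nu_{q'}f)^2\le t_i\,\mathcal E^{q\cup q'},\qquad t_i=2\cdot100^{-i}/K.\tag{7.3}$$

This is clear for $i=0$. For $i\ge1$, let $F(u)=\nu_uf$ on the good children $u$ of $q$ and $q'$. They form a grid with at most two cells removed. So for some constant $\bar F$,

$$\sum_u(F(u)-\bar F)^2\le C(d)M_i^2\sum_{u\sim u'}(F(u)-F(u'))^2.$$

Indeed, give each missing cell the value of a good neighbour and use the Poincaré inequality of the full grid. The added gradients are controlled by detours of bounded length through good cells. By induction, the left side of (7.3) is therefore at most $C'(d)M_i^{2-d}t_{i-1}\mathcal E^{q\cup q'}$. As $d\ge3$, this proves (7.3) when $M$ is large.

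The good children of a good $(i+1)$-box $P$ are connected. So (7.3) gives $|\nu_qf-\nu_Pf|\le M_{i+1}^d(t_i\mathcal E^P)^{1/2}$ for each of them. Summing over $i\ge j$ proves (c), because $M_i$ grows polynomially.

An attaching sequence without repetitions contains at most $(2d+1)M_{i+1}^d$ boxes of level $i$. Hence, for $x\in A$,

$$|f(x)-\nu_Qf|\le C\sum_iM_{i+1}^d\big(t_i\,\mathcal E^{\mathcal U_i(x)}\big)^{1/2}.$$

Sparseness gives $\sum_{x\in A}\mathcal E^{\mathcal U_i(x)}\le(2d+1)8^{i+1}\mathcal E_S(f)$. Minkowski's inequality now gives (b). ∎

### 7.3. Loops through one vertex spread over the box

A $k_0$-box is **full** if all edges touching it have $m_e\ge K'$. Given a full box $Q_{k_0}$, let $o$ be its first even site, and let $Q_{k_0+1},\dots,Q_n$ be its ancestors. Let $\mathcal G_k$ be the event that every edge touching $Q_{k_0}$ carries at least $K'/2$ links of $S$, and that $Q_{k_0},\dots,Q_k$ are good.

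On $\mathcal G_k$, every $f$ with $f(o)=0$ satisfies $f^2\le2V_0\mathcal E_S(f)/K'$ on $Q_{k_0}$. Combining this with Lemma 7.3(b, c), we get for large $L$

$$\sum_{x\in A}f(x)^2\le\frac{3C_1}K\,\mathcal E_S(f)\qquad\text{if $A$ is sparse, attached to $Q_k$, and }|A|\le2^{k_0}.\tag{7.4}$$

**Proposition 7.4.** *There are $p_0,K_0>0$, depending only on $d$ and $\theta$, such that the following holds for fixed $K\ge K_0$. Let $D$ be a random network in which a given box $Q_{k_0}$ is full. Assume that, for every $F\subset E$, all edges of $F$ are thin with probability at most $p_0^{|F|}$. Then the expectation of $\mathbb P_D(\mathcal G_n^c)$ is $o(1)$, uniformly in $Q_{k_0}$ and in the law of $D$.*

*Proof.* Write $\mathbf P$ for the joint law of the network and the routing.

*The first box.* Call an edge touching $Q_{k_0}$ *rich* if at least half of its first $K'$ links are in $S$. Suppose that $x$ is joined to $o$ by rich edges inside $Q_{k_0}$. Then $f(x)^2\le2V_0^{-3}\mathcal E_S(f)$ whenever $f(o)=0$. Apply Lemma 7.2 with a single link and $B=\emptyset$, followed by Markov's inequality. The probability that $x$ is so joined while a given edge at $x$ is not rich is at most $8\theta V_0^{-3/2}$.

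If this happens for no site and no edge, then all edges touching $Q_{k_0}$ are rich. Hence $\mathbf P(\mathcal G_{k_0}^c)\le16d\theta V_0^{-1/2}$.

*Slots.* A **slot** is a triple $(x,e,i)$ with $x\in Q_n$, $e\ni x$ and $1\le i\le K$. It is *occupied* if $e$ is not thin and the $i$-th link of $e$ is in $S$. Otherwise it is *vacant*. At a bad site, at least a fraction $1/4d$ of the slots are vacant.

Let $A$ and $B$ be deterministic sets of slots, each set having distinct sites. Let $x_a$ be the sites of $A$, and $Z$ the set of sites of $B$. Then

$$\mathbf P\big(A\text{ vacant},\ B\text{ occupied},\ (7.2)\big)\le(1+2\sigma)^{|B|}\,\zeta(\eta)^{|A|},\qquad\zeta(\eta)=2p_0^{1/6}+(\theta\sqrt{8\eta})^{1/3}.\tag{7.5}$$

Indeed, the probability that at least a third of the slots of $A$ lie on thin edges is at most $2^{|A|}p_0^{|A|/6}$. Otherwise, at least a third lie on edges that are not thin and at sites of the same parity. Given $D$, Lemma 7.2 applies to their links.

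We will sample at most $b2^k$ independent uniform slots of $Q_k$, where $k\ge k_0$ and $b\ge4$ is a fixed integer. Each sample falls in a new $\lfloor k/2\rfloor$-box with probability $1-o(1)$. If all of them do, their sites form a sparse set, since $b2^k\le8^{\lfloor k/2\rfloor}$.

*A good box is dense.* Let $\mathcal D_k$ be the event that at least a fraction $1-1/b$ of the slots of $Q_k$ are occupied slots at core sites of $Q_k$. Holes of level at least $j_0$ cover at most a fraction $1/3b$ of $Q_k$, for a suitable $j_0=j_0(b)$. By Lemma 7.3(a), each smaller hole contains a bad site attached to $Q_k$. So on $\mathcal G_k\setminus\mathcal D_k$, at least a fraction $\delta=(12db\,s_{j_0}^d)^{-1}$ of the slots are vacant and sit at sites attached to $Q_k$.

Sample a set $A$ of $2^{k_0}$ slots. With probability at least $(\delta/2)^{2^{k_0}}$, they are all of this kind and lie in distinct $\lfloor k/2\rfloor$-boxes. By (7.4), condition (7.2) then holds with $B=\emptyset$ and $\eta=3C_1/K$. Averaging (7.5) over the sample gives

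$$\mathbf P(\mathcal G_k\setminus\mathcal D_k)\le\big(2\zeta(3C_1/K)/\delta\big)^{2^{k_0}}.\tag{7.6}$$

*A dense box has a good parent.* Let $k<n$, and suppose that $\mathcal G_k\cap\mathcal D_k$ occurs while $Q_{k+1}$ is bad. Among the good children of $Q_{k+1}$, the component of $Q_k$ is adjacent to a bad child. That child is attached to $Q_k$. Lemma 7.3(a) provides a sparse set of $2^k$ bad attached sites, out of at most $M_{k+1}^dC_2^{2^k}$ possibilities.

Let $A$ consist of one uniform slot at each of these sites. It is vacant with probability at least $(4d)^{-2^k}$. Let $B$ be an independent sample of $b2^k$ slots of $Q_k$. With probability at least $(1-2/b)^{b2^k}\ge16^{-2^k}$, they are occupied, at core sites, and in distinct $\lfloor k/2\rfloor$-boxes.

In that case (7.4) gives the first inequality of (7.2), with $\sigma=3C_1/K$. Writing $\nu=\nu_{Q_k}f$, Lemma 7.3(b) gives

$$\sum_{a\in A}f(x_a)^2\le\frac{2C_1}K\mathcal E_S(f)+2^{k+1}\nu^2,\qquad b2^k\nu^2\le\frac{2C_1}K\mathcal E_S(f)+2\sum_{z\in Z}f(z)^2.$$

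So the second inequality of (7.2) holds with $\eta=4/b+6C_1/K$. Summing over the possible sets of sites and averaging (7.5), we find

$$\mathbf P(\mathcal G_k\cap\mathcal D_k\setminus\mathcal G_{k+1})\le M_{k+1}^d\Big(64dC_2\,(1+6C_1/K)^b\,\zeta(4/b+6C_1/K)\Big)^{2^k}.\tag{7.7}$$

*Conclusion.* Choose $b$ large, then $p_0$ small and $K_0$ large, so that the brackets in (7.6) and (7.7) are at most $e^{-2}$. Then

$$\mathbf P(\mathcal G_n^c)\le16d\theta V_0^{-1/2}+n\,e^{-2\cdot2^{k_0}}+\sum_{k\ge k_0}M_{k+1}^de^{-2\cdot2^k}.$$

This tends to $0$ because $n\le\log L$ and $2^{k_0}\ge\log\log L$. ∎

On $\mathcal G_n$, a **core edge** is an edge with both endpoints in the core of $Q_n$.

**Proposition 7.5.** *Fix $K$ and $J$. Let $D$ be a network in which $Q_{k_0}$ is full, and let $a$ be any arc. Let $Y_a$ count the links that belong to the same excursion or closed loop as $a$ and lie on core edges with $m_e\le J$. Then $\mathbb E_D[Y_a1_{\mathcal G_n}]=o(|\Lambda|)$, uniformly in $D$, $Q_{k_0}$ and $a$.*

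*Proof.* By reversal, it is enough to count the links that come after $a$. We may assume that the head $y$ of $a$ is not $o$. Condition on the closed loops that do not contain $a$, and delete them. Let $S'\supset S$ be the set of remaining links. By monotonicity, we may define $\mathcal G_n$ and the core using $S'$. Both are then determined by the conditioning.

Cut $a$, and call the network $D'$. As in Lemma 7.2, the conditional law is at most $\theta\,\mathbb P^0_{D'}$. By Lemma 7.1(c), a link with tail $x$ comes after $a$ with probability at most $\theta h(x)$, where $h=G(y,\cdot)\le1$. Moreover,

$$\mathcal E_{S'}(h)\le\mathcal E_{D'}(h)=2h(y)\le2.$$

Fix $\eta>0$. Any set of at most $2^{k_0}$ sites in distinct $k_0$-boxes is sparse. So by (7.4), for large $L$, the core sites with $h\ge\eta$ lie in at most $6C_1/\eta^2$ boxes of level $k_0$. The expected count is thus at most $1+2dJ\theta(\eta|\Lambda|+6C_1V_0/\eta^2)$. Let $L\to\infty$ and then $\eta\to0$. ∎

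## 8. Cycles of the Bose gas

We apply Proposition 6.2 with $p=p_0$, and we fix $\varepsilon$ small enough that $K\ge K_0$. In the next two lemmas, constants may depend on $\varepsilon$.

For a $k_0$-box $Q$ and $F\subset E$, let $\Psi_Q(F)$ be the supremum of $\mathbb P_D(\mathcal G_n^c)$ over all networks in which $Q_{k_0}=Q$ is full and all thin edges belong to $F$. It is increasing in $F$. Let $T_Q$ be the set $T$ of Proposition 6.2 without the edges touching $Q$.

For each value of $T_Q$, choose a network that achieves at least half of the supremum. Proposition 7.4 applies to this random network. Hence $\mathbb E\,\Psi_Q(T_Q)\le\eta_L^2$ for all $Q$, where $\eta_L>0$ tends to $0$.

Call $Q$ **admissible** if $\Psi_Q(T_Q)\le\eta_L$. Call it a **hub** if it is admissible and full. Both notions depend only on $(m_e)$.

**Lemma 8.1.** *With high probability there is a hub.*

*Proof.* Call $Q$ *available* if it is admissible and the paths spend a total time at most $K'$ within distance $r+3$ of it. By Markov's inequality and Proposition 3.1(a), with high probability at least half of the $k_0$-boxes are available. Let $\mathcal A$ be the event that this holds and that there is no hub.

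On $\mathcal A$, choose an available $Q$. For each edge touching $Q$, with even endpoint $x$, insert $K'$ cycles of length two inside $B(x,2)$. Each consists of a link on that edge and a plain path. This adds $j\le2dV_0K'$ cycles. By (6.1), the total weight of these insertions, marks included, is at least $e^{-Cj^2}$.

The insertion creates no bonds, so the old links remain links. The set $T_Q$ is unchanged, and $Q$ becomes a hub. The other sets $T_{Q'}$ can only grow, and only boxes adjacent to $Q$ can become full. So the new configuration has at most $2d+1$ hubs.

The edges touching $Q$ now carry at most $CK'$ links each. There are thus at most $(2d+1)(CK')^j$ ways to identify $Q$ and the ordered list of inserted cycles. Iterating (3.2), we obtain

$$\frac{c|\Lambda|}{V_0}\,e^{-Cj^2}\,\mathbb P(\mathcal A)\le(2d+1)(CK')^j.$$

Since $j$, $K'$ and $V_0$ are $(\log L)^{o(1)}$, we get $\mathbb P(\mathcal A)\to0$. ∎

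We take $Q_{k_0}$ to be the first hub in a fixed order, and we include its existence in the event $\mathcal G_n$. By Proposition 6.1 and admissibility, $\mathcal G_n$ has high probability.

Cut the cycles at the start of every link issued from $o$, and call the resulting sequences of paths **pieces**. A piece is either an excursion or a whole cycle that avoids $o$.

**Lemma 8.2.** *For every $\delta>0$, with high probability every piece has fewer than $\delta|\Lambda|$ paths.*

*Proof.* The *base* of a path is the site of $\mathbb Z^d$ nearest to its starting point. On $\mathcal B$, (3.4) gives $\sum_{z\in\mathbb Z^d}X(z,R)^2\le C(R)|\Lambda|$. This has two consequences:

(i) At most $C(R)|\Lambda|/A^2$ sites have $X(z,R)>A$.

(ii) By Cauchy–Schwarz, at most $C(R)\sqrt\eta\,|\Lambda|$ paths of diameter at most $R$ have their base in any set of $\eta|\Lambda|$ sites.

*Step 1: a large piece contains many plain paths.* Call a path with base $z$ *tame* if its diameter is at most $R_0$ and $X(z,R_0+r+1)\le A_0$. By (i), (ii) and the bound on diameters in $\mathcal B$, we can choose $R_0$ and then $A_0$ so that at most $\delta|\Lambda|/4$ paths are not tame on $\mathcal B$.

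Condition on the paths. By (6.1), a tame path is plain with probability at least $c$. These events are independent for tame paths with distant bases, and each site is the base of at most $A_0/\beta$ tame paths. So among $t$ given tame paths, none is plain with probability at most $e^{-ct}$.

Divide each cycle into blocks of $t$ consecutive paths and a remainder. At most $\delta|\Lambda|/2t$ blocks contain fewer than $t/2$ tame paths. Fix $\xi>0$. If $t$ is large, then with probability at least $1-\xi$, at most $\delta|\Lambda|/4t$ of the other blocks lack a plain tame path. A piece with at least $\delta|\Lambda|$ paths contains at least $\delta|\Lambda|/t-3$ blocks. It then contains at least $2c_1|\Lambda|$ plain tame paths, where $c_1=\delta/10t$.

*Step 2: many of these paths are near the core.* On $\mathcal G_n$, every $j$-box with $j\ge1$ that is not contained in a hole contains a core edge. Holes of level at least $j$ cover at most a fraction $\sum_{i>j}M_i^{-d}$ of $Q_n$, and $Q_n$ contains all but $o(|\Lambda|)$ of the possible bases.

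Put $R=R_0+s_j+1$. Call $(\omega,e)$ a *contact* if $\omega$ is a plain path, $e$ is a core edge with even endpoint $x$, and

$$\omega\subset B(x,R),\qquad X(x,R+r+1)\le A.$$

By (i) and (ii), we can choose $j$ and then $A$ so that, on $\mathcal B\cap\mathcal G_n$, all but $c_1|\Lambda|$ plain tame paths belong to a contact.

Let $Y$ count the triples $(\omega',\omega,e)$ where $(\omega,e)$ is a contact and $\omega'\neq\omega$ lies in the same piece as $\omega$. Outside an event of probability $\xi+o(1)$, a piece with at least $\delta|\Lambda|$ paths forces $Y\ge c_1|\Lambda|(\delta|\Lambda|-1)$. It is therefore enough to prove that

$$\mathbb E[Y1_{\mathcal B\cap\mathcal G_n}]=o(|\Lambda|^2).\tag{8.1}$$

*Step 3: turning a contact into a link.* Replace $\omega$ by three consecutive paths in $B(x,R+1)$ with the same outer endpoints: a plain path, a link on $e$, and a plain path. For a fixed rest, the old paths have total weight at most $C$ by (3.3). The new triples have total weight at least $c$ by (6.1), marks included.

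No bond is created or removed, so the other links are unchanged. The only change in $(m_e)$ is that one value in $[K,A/\beta]$ increases by $1$. For large $L$ this leaves $T$, the hubs and $o$ unchanged. The set $S$ can only grow. So $\mathcal G_n$ still holds and $e$ is still a core edge. The new link lies in the same piece as $\omega'$, and the rest is recovered by deleting this link and its two neighbours.

Let $a(\omega')$ be the arc of $D$ that contains $\omega'$, if there is one. With $J=A/\beta+1$, we have shown that

$$\mathbb E[Y1_{\mathcal B\cap\mathcal G_n}]\le C\,\mathbb E\Big[1_{\{N\le C|\Lambda|\}}\sum_{\omega'}Y_{a(\omega')}\,1_{\mathcal G_n}\Big].$$

The root, the number $N$, and the number of paths in each arc are $\mathcal F$-measurable. Conditioning on $\mathcal F$ and using Propositions 6.1 and 7.5 gives (8.1). ∎

*Proof of Theorem 5.1.* Let $N_o$ be the total number of paths in the excursions from $o$. On $\mathcal G_n$, the core contains at least half of $Q_n$, and each core site meets at least $K$ links of $S$. Together with Proposition 3.1(a), this shows that with high probability

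$$c|\Lambda|/\varepsilon\le N_o\le C|\Lambda|/\varepsilon,$$

where $c,C$ do not depend on $\varepsilon$. Pass to a subsequence along which $N_o/|\Lambda|$ converges in law, and call the limit $\rho$.

Condition on $\mathcal F$ and on the bijections at all vertices other than $o$. This determines $N_o$ and the sizes of all pieces. By Lemma 8.2, the largest piece divided by $N_o$ tends to $0$ in probability. In particular, the cycles that avoid $o$ do not contribute to the limit.

The other cycles are obtained by joining the excursions according to a permutation with weights $\theta^{\#\text{cycles}}$. By Lemma 4.1, the conditional law of $(\ell_j/N_o)_j$ converges in probability to PD($\theta$). This limit does not depend on the conditioning, which gives the independence from $\rho$. ∎

*Proof of Theorem 5.2.* Let $a_j$ be the spin state of the $j$-th longest cycle. Then

$$\frac{N_a-N/\theta}{|\Lambda|}=\sum_j\frac{\ell_j}{|\Lambda|}\Big(1\{a_j=a\}-\frac1\theta\Big).$$

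Given the cycles, the terms with $j>k$ are independent and centred. Their total variance is at most $\ell_kN/|\Lambda|^2\le N^2/(k|\Lambda|^2)$, which on $\mathcal B$ tends to $0$ as $k\to\infty$, uniformly in $L$. By Theorem 5.1, the vector converges in law to

$$\rho\cdot\Big(\sum_jZ_j1\{a_j=a\}-\frac1\theta\Big)_{a=1}^\theta.$$

A PD($\theta$) sequence consists of the normalised jumps of a gamma process run for time $\theta$ [Pit]. Colouring the jumps uniformly with $\theta$ colours gives $\theta$ independent standard exponential totals. After normalisation, these have the law of $(|u_a|^2)_a$. The last claim follows from Fatou's lemma and $\rho\ge c/\varepsilon$. ∎

## References

[AB] T. van Aardenne-Ehrenfest, N. G. de Bruijn, *Circuits and trees in oriented linear graphs*, Simon Stevin 28 (1951).

[BeU] C. Benassi, D. Ueltschi, *Loop correlations in random wire models*, arXiv:1807.06564.

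[BU] V. Betz, D. Ueltschi, *Spatial random permutations and Poisson–Dirichlet law of cycle lengths*, Electron. J. Probab. 16 (2011).

[Din] J. Ding, *Asymptotics of cover times via Gaussian free fields: bounded-degree graphs and general trees*, arXiv:1103.4402.

[DSZ] M. Disertori, T. Spencer, M. R. Zirnbauer, *Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model*, Commun. Math. Phys. 300 (2010).

[EL] E. Eisenberg, E. H. Lieb, *Polarization of interacting bosons with spin*, Phys. Rev. Lett. 89 (2002).

[EP] D. Elboim, R. Peled, *Limit distributions for Euclidean random permutations*, Commun. Math. Phys. 369 (2019).

[ES] R. G. Edwards, A. D. Sokal, *Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm*, Phys. Rev. D 38 (1988).

[Fey] R. P. Feynman, *Atomic theory of the λ transition in helium*, Phys. Rev. 91 (1953).

[Gin] J. Ginibre, *Some applications of functional integration in statistical mechanics*, Les Houches lectures (1970).

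[GRR] A. M. Garsia, E. Rodemich, H. Rumsey, *A real variable lemma and the continuity of paths of some Gaussian processes*, Indiana Univ. Math. J. 20 (1970).

[GUW] C. Goldschmidt, D. Ueltschi, P. Windridge, *Quantum Heisenberg models and their probabilistic representations*, Contemp. Math. 552 (2011).

[KTW] A. Klippel, L. Taggi, W. Wu, *Dimer model and random lattice permutations with general weights*, arXiv:2609.29671.

[Lew] M. Lewin, *Geometric methods for nonlinear many-body quantum systems*, J. Funct. Anal. 260 (2011).

[LJ] Y. Le Jan, *Markov loops, complex free field and Eulerian circuits*, arXiv:1405.2879.

[OAI] OpenAI, *The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet*, preprint (2026), github.com/openai/math.

[Pit] J. Pitman, *Combinatorial Stochastic Processes*, Lecture Notes in Math. 1875, Springer (2006).

[QT] A. Quitmann, L. Taggi, *Macroscopic loops in the Bose gas, Spin O(N) and related models*, arXiv:2201.04047.

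[Rát] B. Ráth, *A short proof of the phase transition for the vacant set of random interlacements*, Electron. Commun. Probab. 20 (2015).

[Süt1] A. Sütő, *Percolation transition in the Bose gas* I, II, J. Phys. A 26 (1993) and 35 (2002).

[Süt2] A. Sütő, *Bose–Einstein condensation of interacting bosons: a two-step proof*, preprint.

[Uel1] D. Ueltschi, *Feynman cycles in the Bose gas*, J. Math. Phys. 47 (2006).

[Uel2] D. Ueltschi, *Universal behaviour of 3D loop soup models*, arXiv:1703.09503.
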